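# Normal heat conduction in Hamiltonian networks of chaotic oscillators

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider networks of identical oscillators with hyperbolic internal dynamics and a smooth nearest neighbour interaction. The dynamics is autonomous and Hamiltonian, with no noise, thermostat or external force. We assume an open non-degeneracy condition and a small but fixed coupling. We prove that the entropy produced from a local Gibbs state, averaged in time, is bounded above and below by multiples of the corresponding quantity for the discrete heat equation, up to an initial layer. The constants are uniform in time and in the size of the network, and the temperature differences need not be small. In particular, the heat current through a wire of length $N$ between two Hamiltonian reservoirs is of exact order $1/N$, as Fourier's law predicts, and the Green–Kubo integrals are bounded away from $0$ and $\infty$. The proof writes currents and temperature gradients as divergences along stable and unstable directions, and bounds these divergences by the entropy production.

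## 1 Introduction

Oscillator networks in contact with heat reservoirs are the standard models of heat conduction. In the harmonic case much is known about their entropy production, including its large deviations [JPS]. However, a homogeneous harmonic chain carries a current that does not decay with its length $N$ [RLL], whereas Fourier's law requires a current of order $1/N$. Many anharmonic networks have a unique steady state [EPR, CEHR], but the proofs do not give the dependence of the current on $N$. Deriving Fourier's law for some Hamiltonian model is the problem posed by Bonetto, Lebowitz and Rey-Bellet [BLR].

The known derivations use a random bulk dynamics [KMP, BO], non-interacting particles [BS], or a low density limit (see [BGS]). Three results on chaotic dynamics are closest to ours.

- Dolgopyat and Liverani [DL] treat finitely many coupled geodesic flows in the limit of vanishing coupling, and obtain a diffusion process for the energies. Related programs are developed in [GG, Ru].
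- Bricmont and Kupiainen [BK] prove diffusion for a class of non-Hamiltonian coupled maps with a conserved quantity.
- Canestrari, Liverani and Olla [CLO] derive the heat equation for a harmonic chain in an external chaotic field. The time scale of the field is at most $N^{-\alpha}$ with $\alpha>6$, and the case of parameters independent of $N$ is left open.

In this paper we prove the scaling predicted by Fourier's law, from above and from below, for a fixed Hamiltonian. To our knowledge this was not known for any smooth, autonomous, spatially homogeneous system of interacting oscillators.

The result has two limitations. We do not prove that $N$ times the current converges, and so we do not derive the heat equation. Also, the oscillators are not point masses in a potential: they are harmonic oscillators in action-angle variables, with the rotation of the angle replaced by an Anosov flow.

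The argument has four steps.

**Step 1: Stable and unstable fields.** To each oscillator we attach a contracting and an expanding vector field of the coupled dynamics. Both preserve the energy and satisfy estimates uniform in the network.

**Step 2: An entropy estimate.** The evolved state is almost invariant along the expanding fields. The square of its failure to be invariant along the contracting fields is bounded by the entropy production. The link between entropy production and the structure of states along stable manifolds comes from work on multibaker maps and Lorentz gases [DGG]. Our estimate plays the role of the Dirichlet form bound in the entropy method for stochastic dynamics [GPV].

**Step 3: Holonomies.** Moving the contracting fields along the expanding ones generates all local exchanges of energy. This is a quantitative form, uniform in the volume, of accessibility for partially hyperbolic systems (see [BW]). Stable and unstable bundles are in general only Hölder continuous. We avoid this difficulty by pairing a weak contraction with a strong expansion, as in the usual bunching arguments.

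**Step 4: Comparison with the heat equation.** By Steps 2 and 3, the entropy production controls both the squared currents and the squared temperature gradients. Consider a wire with current $J$ and inverse temperature difference $\Delta$. Its entropy production rate is $J\Delta$, so the two bounds read $NJ^2\lesssim J\Delta$ and $\Delta^2/N\lesssim J\Delta$. Thus $J$ is of order $\Delta/N$.

Section 2 describes the model and Section 3 states the main results. Section 4 gives admissible potentials and applies the results to specific networks. The main results are proved in Section 5.

## 2 The model

Let $\mathsf C=\begin{pmatrix}2&1\\1&1\end{pmatrix}$, with eigenvalues $e^{\pm\ell}$, $\ell>0$, and set $\mathsf M=\mathsf C\oplus\mathsf C^4$. The phase space of one oscillator is the quotient of $]0,\infty[\times\mathbb R\times\mathbb T^4\times\mathbb T^4$ by
$$
(I,\phi+\ell,q,p)\sim(I,\phi,\mathsf Mq,\mathsf M^{-1}p),
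$$
with symplectic form $dI\wedge d\phi+dp\wedge dq$. The free Hamiltonian is the action $I$. Its level sets are compact, and on each of them the flow is the suspension of a hyperbolic automorphism of $\mathbb T^8$.

Our Hamiltonians, states and observables do not depend on $p$, so we omit this variable. What remains is $z=(I,\phi,q)\in\Xi=[0,\infty[\times\mathcal N$, where $\mathcal N$ is a compact manifold and we have added the boundary $I=0$. Divergences refer to the Liouville measure $dI\,d\phi\,dq$.

Choose unit vectors $s\in\mathbb R^2\oplus0$ and $u\in0\oplus\mathbb R^2$ with $\mathsf Ms=e^{-\ell}s$ and $\mathsf Mu=e^{4\ell}u$. Write $\partial_s=s\cdot\nabla_q$ and $\partial_u=u\cdot\nabla_q$. The fields
$$
X=\partial_\phi,\qquad S=e^{\phi}\partial_s,\qquad U=e^{-4\phi}\partial_u
$$
are well defined and divergence free on $\mathcal N$, and
$$
[X,S]=S,\qquad[X,U]=-4U,\qquad[S,U]=0.
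$$

A function on $\Xi^n$ belongs to $C_b^\infty$ if it is bounded, together with all its iterated derivatives along the actions and along smooth vector fields on $\mathcal N^n$. Set $a(I)=1-e^{-I}$. By Taylor's formula, if $f\in C_b^\infty$ vanishes at $I=0$, then $f/a(I)\in C_b^\infty$.

Let $(\mathcal V,\mathcal E)$ be a finite graph of maximal degree at most $d$, with arbitrarily oriented edges. Fix $P\in C_b^\infty(\Xi)$ and a symmetric $V\in C_b^\infty(\Xi^2)$, each vanishing whenever one of its actions does. The Hamiltonian of the network is
$$
H=\sum_{x\in\mathcal V}I_x+\epsilon W,\qquad W=\sum_{x\in\mathcal V}P(z_x)+\delta\sum_{(x,y)\in\mathcal E}V(z_x,z_y),
$$
with $0<\delta\le1$. We write $\partial_x=\partial/\partial I_x$, $H_x=\partial_xH$ and $a_x=a(I_x)$, and take $\epsilon$ so small that $\frac12\le H_x\le2$. The Hamiltonian vector field is
$$
A=\sum_xA_x,\qquad A_x=H_xX_x-(X_xH)\partial_x .
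$$
Each $A_x$ is divergence free, annihilates $H$, and is tangent to all the faces $\{I_y=0\}$. Hence the flow $\Phi_t$ of $A$ is complete and preserves the positivity of the actions. Note that the speed $H_x$ of each chaotic motion depends on the state of the neighbouring oscillators.

To state our assumption, lift the angles to $\mathbb R$ and set $z^{t,b}=(I,\phi+t,q+bu)$. Define the Melnikov integrals
$$
M^P_b(z)=\int_{\mathbb R}\big[\partial_sP(z^{t,b})-\partial_sP(z^{t,0})\big]dt,
$$
$$
M^V_b(z,z')=\int_{\mathbb R}\big[\partial_sV(z^{t,0},z'^{\,t,b})-\partial_sV(z^{t,0},z'^{\,t,0})\big]dt,
$$
where $\partial_s$ acts on the first argument. The integrands, and their derivatives in the actions and angles, are $O(e^{-t})$ as $t\to\infty$ and $O(e^{3t})$ as $t\to-\infty$.

> **Assumption (M)** There are a finite set $\mathcal B\subset\mathbb R$ and $c_0>0$ such that, whenever $\phi,\phi'\in[-\ell,\ell]$,
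> $$\sum_{b\in\mathcal B}(\partial_IM_b^P)^2\ge c_0,\qquad\sum_{b\in\mathcal B}(\partial_\phi M_b^V)^2\ge c_0\,a(I)^2a(I')^2 .$$

This is an open condition on $(P,V)$, and it does not involve the graph. Section 4.1 gives an explicit example.

## 3 Main results

Throughout this section we fix $d$, an interval $[\beta_-,\beta_+]\subset\,]0,\infty[$, and potentials satisfying (M). We assume that
$$
0<\delta\le\eta,\qquad0<\epsilon\le\eta\delta,
$$
where $\eta>0$ is sufficiently small, depending only on these data. The positive constants $c$ and $C$ may also depend on $\epsilon$ and $\delta$. **They do not depend on the graph, the temperature profile or the time.**

### 3.1 Entropy production, currents and temperatures

The local energies
$$
h_x=I_x+\epsilon P(z_x)+\tfrac12\epsilon\delta\sum_{y\sim x}V(z_x,z_y)
$$
add up to $H$. Since $A_yH=0$, they satisfy
$$
Ah_y=\sum_{x\sim y}j_{xy},\qquad j_{xy}=A_xh_y-A_yh_x=\tfrac12\epsilon\delta\,(A_x-A_y)V(z_x,z_y).\tag{3.1}
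$$
Thus $j_{xy}$ is the energy current from $x$ to $y$.

As a thermometer we use the bounded local function
$$
\psi_x=H_x\,e^{-H}\int_0^{I_x}e^{H}\,dI_x',
$$
where all other variables are frozen in the integral. An integration by parts gives, for $\beta_0>0$,
$$
\int_0^\infty\psi_x\,e^{-\beta_0H}dI_x=\frac1{1+\beta_0}\int_0^\infty e^{-\beta_0H}dI_x.\tag{3.2}
$$
So $\psi_x$ has mean $(1+\beta_0)^{-1}$ in equilibrium at inverse temperature $\beta_0$.

Given a profile $\beta\in[\beta_-,\beta_+]^{\mathcal V}$, set $B=\sum_x\beta_xh_x$. The local Gibbs state $\nu$ is the probability measure with density proportional to $e^{-B}$. Its evolution $\nu_t$ has density proportional to $e^{-B\circ\Phi_{-t}}$. As in [JPR], the entropy produced up to time $T$ is
$$
\Sigma(T)=\sum_x\beta_x\big(\nu_T(h_x)-\nu(h_x)\big)=\mathrm{Ent}(\nu_T|\nu)=\mathrm{Ent}(\nu|\nu_{-T}).\tag{3.3}
$$
Here $\mathrm{Ent}(\mu|\mu')=\mu(\log d\mu/d\mu')\ge0$.

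For $f\in\mathbb R^{\mathcal V}$, let $\|f\|$ be the Euclidean norm and let
$$
\mathcal D(f)=\sum_{(x,y)\in\mathcal E}(f_x-f_y)^2=\langle f,Lf\rangle,
$$
where $L$ is the graph Laplacian.

**Theorem 3.1** *For all $T>0$,*
$$
\int_0^T\sum_{(x,y)\in\mathcal E}\Big(\nu_t(j_{xy})^2+\nu_t(\psi_x-\psi_y)^2\Big)dt\le C\big(\Sigma(T)+\mathcal D(\beta)\big).
$$

### 3.2 Comparison with the heat equation

For the equation $\dot f=-Lf$, the analogue of $\Sigma(T)$ is $\langle\beta,(1-e^{-TL})\beta\rangle$. This number lies between $K_T$ and $2K_T$, where
$$
K_T=\Big\langle\beta,\frac{TL}{1+TL}\beta\Big\rangle=\min_f\big(\|\beta-f\|^2+T\mathcal D(f)\big).
$$

**Theorem 3.2** *For all $T\ge1$ the following hold.*

1. $\Sigma(T)\le CK_T$.
2. $\displaystyle\frac1T\int_0^T\Sigma(t)\,dt\ge cK_T-C\mathcal D(\beta)$.
3. $\Sigma(T)\ge\theta\,(cK_T-CK_{\theta T})-C\mathcal D(\beta)$ *for all $\theta\in\,]0,1]$.*

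**Remark 3.3** The term $\mathcal D(\beta)$ is comparable to $K_1$, so it represents an initial layer. Part (3) gives a lower bound at each large time whenever $K_T$ grows like a power of $T$. This is the case in all the examples below.

## 4 Examples

### 4.1 Potentials satisfying Assumption (M)

Take $\rho\in C_0^\infty(]0,\ell[)$ with integral $1$. Take also $\rho_1,\rho_2\in C_0^\infty(]0,\ell[^2)$ such that the functions $R_k(\alpha)=\int\rho_k(\alpha+t,t)\,dt$ have two properties:

- each $R_k$ is supported in an interval of length less than $\ell$;
- the sets $\{R_1'\ne0\}$ and $\{R_2'\neq0\}$ cover $\mathbb R$ modulo $\ell$.

This is possible because $R_k$ can be any element of $C_0^\infty(]-\ell,\ell[)$. For $\phi,\phi'\in[0,\ell]$, set
$$
P(z)=\rho(\phi)\big[\cos(I+2\pi(q_1+q_3))-\cos2\pi(q_1+q_3)\big],
$$
$$
V(z,z')=a(I)a(I')\big[v(z,z')+v(z',z)\big],\qquad v(z,z')=\sum_{k=1,2}\rho_k(\phi,\phi')\cos2\pi(q_1+kq_3').
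$$
The derivative $\partial_s$ in $z$ annihilates $v(z',z)$. With phases $\alpha_n$ and $\alpha_{knm}$ independent of $b$, we find
$$
\partial_IM_b^P=-2\pi s_1\sum_{n\in\mathbb Z}e^{-n\ell}\big[\cos(\alpha_n+2\pi u_3e^{4n\ell}b)-\cos\alpha_n\big],
$$
$$
\frac{\partial_\phi M_b^V}{a(I)a(I')}=-2\pi s_1\sum_{k,n,m}e^{-n\ell}R_k'\big(\phi-\phi'-(n-m)\ell\big)\big[\sin(\alpha_{knm}+2\pi ku_3e^{4m\ell}b)-\sin\alpha_{knm}\big].
$$

As functions of $b$, both series converge as tempered distributions. We have $s_1u_3\ne0$, and the numbers $ke^{4m\ell}$ are distinct and isolated in $]0,\infty[$. In the second series at most one $n$ contributes for each $(k,m)$, and for some $k$ one does. Hence, at every point $(z,z')$, neither series vanishes identically in $b$. Both are continuous functions of $I$ modulo $2\pi$ and of $\phi,\phi',q,q'$. Compactness now gives (M).

### 4.2 A wire between two reservoirs

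Consider the path $0,1,\dots,N$. Identify its endpoints with the centres of two copies of the cube $[-R,R]^3\cap\mathbb Z^3$, which serve as reservoirs. Let $\beta=\beta_L$ on the left cube and on the sites $x<N/2$ of the path. Let $\beta=\beta_R$ elsewhere, with $\Delta=\beta_R-\beta_L>0$.

Denote by $Q(T)$ the mean energy gained by the right part up to time $T$, and set $w_x=T^{-1}\int_0^T\nu_t(\psi_x)\,dt$.

**Theorem 4.1** *There is a constant $C_0$ such that, whenever $C_0N^2\le T\le R^2$,*
$$
c\,\frac\Delta N\le\frac{Q(T)}T\le C\,\frac\Delta N .
$$
*Moreover, for $0\le x,y\le N$,*
$$
|w_x-w_y|\le C\Delta\sqrt{\frac{|x-y|}N},\qquad\Big|w_0-\frac1{1+\beta_L}\Big|+\Big|w_N-\frac1{1+\beta_R}\Big|\le\frac{C\Delta}{\sqrt N}.
$$

In particular, these bounds hold for every steady state value obtained by letting $R\to\infty$ and then $T\to\infty$ along subsequences. The second statement shows that the temperature drops in the bulk of the wire. In the harmonic chain it drops at the contacts [RLL].

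**Proof.** Conservation of energy gives $\Sigma(T)=\Delta\,Q(T)$, and $\mathcal D(\beta)=\Delta^2$. Interpolating linearly along the wire, we get $K_t\le\Delta^2(N+t/N)$ for all $t>0$.

By transience, $g(0)^2\le C\mathcal D(g)$ for finitely supported $g$ on $\mathbb Z^3$. Using a cutoff with gradient $O(1/R)$, we deduce that every function on a cube satisfies
$$
g(0)^2\le C\big(\mathcal D(g)+R^{-2}\|g\|^2\big).\tag{4.1}
$$
Apply this to $f-\beta$ on both cubes, and use $(f_0-f_N)^2\le N\mathcal D(f)$. This gives $\Delta^2\le CN\mathcal D(f)+CR^{-2}\|f-\beta\|^2$ for every $f$. Hence $K_T\ge c\Delta^2T/N$. The first claim follows from Theorem 3.2 (1) and (3), by choosing first $\theta$ small and then $C_0$ large.

By (5.10) and (5.11) below, $T\mathcal D(w)+\|w-(1+\beta)^{-1}\|^2\le CK_T\le C\Delta^2T/N$. The second claim follows from the Cauchy–Schwarz inequality and (4.1). $\square$

### 4.3 Isolated systems

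**Two half-chains in contact.** Take a chain of $2N$ sites whose halves have inverse temperatures differing by $\Delta$. For $1\le T\le N^2$, $K_T$ is comparable to $\Delta^2\sqrt T$. Indeed, the upper bound follows by interpolating over $\sqrt T$ sites. The lower bound follows from the inequality $g(0)^2\le CT^{-1/2}(\|g\|^2+T\mathcal D(g))$ at the inner endpoint of each half. By Theorem 3.2, the transferred heat satisfies
$$
c\,\Delta\sqrt T\le Q(T)\le C\Delta\sqrt T,\qquad C_0\le T\le N^2 .
$$

**The Green–Kubo integral.** Let $\mu$ be the Gibbs state at $\beta_0\in\,]\beta_-,\beta_+[$. Let $f\ne0$ satisfy $Lf=\lambda f$ with $\lambda>0$, for instance $f_x=\cos(k\cdot x)$ on a discrete torus of any dimension. Set $E=\sum_xf_xh_x$. For $\beta=\beta_0+\alpha f$ we have
$$
\Sigma(T)=\tfrac12\alpha^2\mu\big((E\circ\Phi_T-E)^2\big)+O(\alpha^3),\qquad K_T=\frac{\alpha^2T\,\mathcal D(f)}{1+\lambda T}.
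$$
Letting $\alpha\to0$ in Theorem 3.2 and using (3.1), we obtain
$$
c\le\frac1{T\mathcal D(f)}\,\mu\bigg[\Big(\int_0^T\sum_{(x,y)\in\mathcal E}(f_y-f_x)\,j_{xy}\circ\Phi_t\,dt\Big)^2\bigg]\le C,\qquad C_0\le T\le\lambda^{-1}.
$$
Up to the factor $\beta_0^2/2$, the middle term is the Green–Kubo conductivity at wave number $k$ and time $T$. All its limit points as $k\to0$ and then $T\to\infty$ are therefore finite and positive.

## 5 Proofs

Until Part (c) of Section 5.5, constants are also independent of $\epsilon$ and $\delta$. A superscript $\circ$ denotes the value of an object at $\epsilon=0$. The test functions and the coefficients of the vector fields below belong to $C_b^\infty$, although only the stated bounds are uniform. We integrate by parts only along fields tangent to the faces $\{I_x=0\}$, so there are no boundary terms.

### 5.1 Norms and a transport estimate

An *array* is a family of functions $g=(g_{i_1\dots i_n})$ with $n\ge1$. Each index is a site or an edge, possibly with a label from a fixed finite set. Let $D_\alpha$ run through the fields $\partial_x,X_x,S_x$ for $x\in\mathcal V$. The fields $U_x$ are not included. Write $Dg=(D_\alpha g_{i_1\dots i_n})$, an array with one more index, and set
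$$
|g|_0=\max_r\max_{i_r}\sum_{(i_l)_{l\ne r}}\sup|g_{i_1\dots i_n}|,\qquad|g|_k=\sum_{j\le k}|D^jg|_0 .
$$
The notation $g=O_k(r)$ means $|g|_k\le Cr$. We use the following facts without further mention.

- If $g$ and $g'$ have an index in common, then $|gg'|_0\le|g|_0|g'|_0$. To see this, sum first over the other indices of the factor that does not carry the fixed index. By Leibniz's rule, $|gg'|_k\le C|g|_k|g'|_k$.
- Identifying two indices does not increase the norms. Neither does summing over an index, provided one index remains.
- For two indices, the matrix $(\sup|g_{ij}|)$ has $\ell^2$ operator norm at most $|g|_0$, by the Schur test.

An array is *local* if its entries are uniformly bounded in $C_b^\infty$, vanish unless their indices are within a bounded distance of each other, and depend only on oscillators within a bounded distance of the indices. A local array is $O_k(1)$ for every $k$.

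**Lemma 5.1** *Let $Y=Y^\circ+\epsilon\sum_\alpha\xi_\alpha D_\alpha$ be a complete vector field with $\xi=O_k(1)$. Assume that $[D_\alpha,Y^\circ]=\lambda_\alpha D_\alpha$ for constants $\lambda_\alpha\le\lambda$, where $\lambda\ge0$. Let the array $g(t)$ satisfy*
$$
\partial_tg=Yg-\mu g+\epsilon\mathcal Lg+r,\qquad|\mathcal Lg|_k\le C|g|_k,
$$
*where $\mu\in\mathbb R$. Then, with $\kappa=k\lambda-\mu+C\epsilon$,*
$$
|g(t)|_k\le e^{\kappa t}|g(0)|_k+\int_0^te^{\kappa(t-t')}|r(t')|_k\,dt'.
$$
*The same holds if $Y=Y_i$ depends on one index $i$ of $g$, with $(\xi_{i\alpha})=O_k(1)$, and the entries with index $i$ are defined on a domain invariant under $Y_i$.*

**Proof.** We have $[D_\alpha,Y]=\lambda_\alpha D_\alpha+\epsilon\sum_{\alpha'}\xi'_{\alpha\alpha'}D_{\alpha'}$ with $\xi'=O_{k-1}(1)$. For $j\le k$, apply $D_{\alpha_1}\cdots D_{\alpha_j}$ to the equation. This gives
$$
(\partial_t-Y+\mu-\lambda_{\alpha_1}-\dots-\lambda_{\alpha_j})D^jg=D^jr+O_0(\epsilon|g|_k).
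$$
Integrate each entry along the flow of $Y$, take suprema, sum, and apply Gronwall's lemma. $\square$

The lemma applies to $Y=A$ with $\lambda=0$, and to $Y=-A$ with $\lambda=1$.

### 5.2 Energy preserving vector fields

Set $\bar\partial_x=H_x^{-1}\partial_x$, and $\bar Z_x=Z_x-(Z_xH)\bar\partial_x$ for $Z\in\{X,S,U\}$. The *central fields* $F_i$, $i\in\mathcal V\cup\mathcal E$, are
$$
F_x=\bar X_x,\qquad F_{(x,y)}=a_xa_y(\bar\partial_x-\bar\partial_y).
$$
The fields $\bar Z_x$ and $F_i$ annihilate $H$ and are tangent to all faces. The fields $F_i$ and $\bar S_x$ are combinations of the $D_\alpha$ with local coefficients. Note that $A=\sum_xH_xF_x$.

**Lemma 5.2** *We have $[\bar X_x,\bar S_x]=\bar S_x$ and $[\bar X_x,\bar U_x]=-4\bar U_x$. Apart from these and their opposites, every bracket of a field $\bar Z_x$ with a field $\bar Z'_y$ or $F_e$, $e\in\mathcal E$, has the form $\epsilon\sum_ig_iF_i$. The brackets $[F_e,F_{e'}]$ have the form $\sum_ig_iF_i$. In each case the coefficients form a local array, smooth in $\epsilon$.*

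**Proof.** Let $Y_x$ be one of $\bar\partial_x,\bar X_x,\bar S_x,\bar U_x$, and let $Y'_y$ be one of the same fields at $y$. Since $Y_xH$ and $Y'_yH$ are constant, $[Y_x,Y'_y]$ annihilates $H$.

If $x=y$, the bracket is therefore determined by its component along $\mathcal N$. This gives the two stated relations, and shows that the other brackets at one site vanish.

If $x\neq y$, the bracket has only $\partial_x$ and $\partial_y$ components, so
$$
[Y_x,Y'_y]=\epsilon g\,(\bar\partial_x-\bar\partial_y).\tag{5.1}
$$
Its $\partial_x$ component is $-Y'_y(H_x^{-1})$ if $Y_x=\bar\partial_x$, and $Y'_y(H_x^{-1}Z_xH)$ if $Y_x=\bar Z_x$. Hence $g$ is local and vanishes unless $x\sim y$. It is divisible by $a_x$ when $Y_x\neq\bar\partial_x$ and, by symmetry, by $a_y$ when $Y_y'\ne\bar\partial_y$. This settles $[\bar Z_x,\bar Z'_y]$.

Next,
$$
[\bar Z_v,F_{(x,y)}]=\bar Z_v(a_xa_y)(\bar\partial_x-\bar\partial_y)+a_xa_y[\bar Z_v,\bar\partial_x-\bar\partial_y].
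$$
The function $\bar Z_v(a_xa_y)$ is divisible by $\epsilon a_xa_y$. By (5.1), the last term is $\epsilon$ times a combination of the central fields of the edges joining $v$ to $x$ or $y$. The same expansion treats $[F_e,F_{(x,y)}]$, because $F_e(a_xa_y)$ is divisible by $a_xa_y$. $\square$

Since $[A,Z]=\sum_y\big(H_y[F_y,Z]-(ZH_y)F_y\big)$, there are local arrays $r,r',r''$ such that
$$
[A,\bar S_x]=H_x\bar S_x+\epsilon\sum_ir_{xi}F_i,\qquad[A,\bar U_x]=-4H_x\bar U_x-\epsilon\sum_ir'_{xi}F_i,\qquad[A,F_i]=\epsilon\sum_jr''_{ij}F_j.\tag{5.2}
$$
The entries of $r$ and $r'$ indexed by an edge $e$ come from (5.1) applied to $[\bar X_y,\bar Z_x]$, for which $g^\circ=Z_xX_yW$. So they vanish unless $x\in e$, and at $\epsilon=0$ they depend only on the two oscillators of $e$.

### 5.3 Stable and unstable fields

For $\tau\ge0$, define
$$
S_x^\tau=e^{\phi_x}\,\Phi_\tau^*\big(e^{-\phi_x}\bar S_x\big),\qquad U_x^\tau=e^{-4\phi_x}\,\Phi_{-\tau}^*\big(e^{4\phi_x}\bar U_x\big),
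$$
where $^*$ denotes pull-back. These fields do not depend on the lift of $\phi_x$. Since $\dot\phi_x\ge\frac12$, for $0\le t\le\tau$ we have
$$
|S_x^\tau(f\circ\Phi_t)|\le e^{-t/2}\sup|S_x^{\tau-t}f|,\qquad|U_x^\tau(f\circ\Phi_{-t})|\le e^{-2t}\sup|U_x^{\tau-t}f|.\tag{5.3}
$$

**Lemma 5.3** *We can write $S_x^\tau=\bar S_x+\epsilon\sum_i\sigma_{xi}F_i$ and $U_x^\tau=\bar U_x+\epsilon\sum_i\upsilon_{xi}F_i$, and the following hold uniformly in $\tau$.*

1. *The arrays $\sigma,\upsilon$ are $O_3(1)$, and $\sigma-\sigma^\circ$, $\upsilon-\upsilon^\circ$ are $O_2(\epsilon)$.*
2. *For an edge $e$, the entries $\sigma_{xe}^\circ,\upsilon^\circ_{xe}$ vanish unless $x\in e$, and depend only on the oscillators of $e$.*
3. $\sum_x\big(\sup|S_x^\tau B|^2+\sup|U_x^\tau B|^2\big)\le C\mathcal D(\beta)$.

**Proof.** The fields solve
$$
\partial_\tau S_x^\tau=[A,S_x^\tau]-H_xS_x^\tau,\qquad\partial_\tau U_x^\tau=-[A,U_x^\tau]-4H_xU_x^\tau .
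$$
By (5.2), they have the stated form, where $\sigma$ and $\upsilon$ vanish at $\tau=0$ and solve
$$
\partial_\tau\sigma=(A-H_x)\sigma+\epsilon\sigma r''+r,\qquad\partial_\tau\upsilon=(-A-4H_x)\upsilon-\epsilon\upsilon r''+r'.
$$
Here $H_x=1+\epsilon\partial_xW$. Apply Lemma 5.1 with $k=3$, taking $(\lambda,\mu)=(0,1)$ for $\sigma$ and $(\lambda,\mu)=(1,4)$ for $\upsilon$. In both cases $\kappa=-1+C\epsilon<0$, which gives the bounds $O_3(1)$. This is the reason for the power $4$ in $\mathsf M$.

The differences $\sigma-\sigma^\circ$ and $\upsilon-\upsilon^\circ$ solve the same equations with sources $O_2(\epsilon)$ in place of $r$ and $r'$. This proves (1). At $\epsilon=0$ the equations for different entries decouple and the flow is a product flow, so (2) follows from the same property of $r$ and $r'$.

If $Z$ is one of $\bar S_x,\bar U_x,F_x,F_{(x,y)}$, then $ZB=\sum_v(\beta_v-\beta_x)Zh_v$. The functions $Zh_v$ are bounded, and vanish unless $v$ is within distance $2$ of $x$. Part (3) now follows from (1) and the Schur test. $\square$

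### 5.4 The entropy estimate

Set $\Lambda(T)=\Sigma(T)+\mathcal D(\beta)$. We shall use the entropy inequality
$$
\mu(G)\le\mathrm{Ent}(\mu|\mu')+\log\mu'(e^G).\tag{5.4}
$$

**Proposition 5.4** *Let $\tau\ge T>0$, and let $g=(g_{ex})$ be an array indexed by edges and sites.*

1. *If $|g|_0\le1$ and $f_e=\operatorname{div}\sum_xg_{ex}U_x^\tau$, then $\int_0^T\sum_e\nu_t(f_e)^2dt\le C\mathcal D(\beta)$.*
2. *If $|g|_2\le1$ and $f_e=\operatorname{div}\sum_xg_{ex}S_x^\tau$, then $\int_0^T\sum_e\nu_t(f_e)^2dt\le C\Lambda(T)$.*

**Proof.** (1) Integrating by parts,
$$
\nu_t(f_e)=\sum_x\nu_t\big(g_{ex}U_x^\tau(B\circ\Phi_{-t})\big).
$$
By (5.3) and Lemma 5.3 (3), $\sum_e\nu_t(f_e)^2\le Ce^{-4t}\mathcal D(\beta)$.

(2) Let $v:[0,T]\to\mathbb R^{\mathcal E}$ be continuous. Define
$$
G_t=\int_t^T\sum_ev_e(t')\,f_e\circ\Phi_{t'-t}\,dt',\qquad Y_t=\sum_{e,x}v_e(t)\,g_{ex}S_x^\tau,
$$
$$
\mathcal Z(t)=\nu_{t-T}(e^{G_t})=\nu\Big(\exp\int_t^T\sum_ev_e(t')\,f_e\circ\Phi_{t'-T}\,dt'\Big).
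$$
Then $\mathcal Z(T)=1$. Differentiating the last expression and integrating by parts gives
$$
\mathcal Z'(t)=-\nu_{t-T}\big(e^{G_t}\operatorname{div}Y_t\big)=\nu_{t-T}\Big(e^{G_t}\,Y_t\big(G_t-B\circ\Phi_{T-t}\big)\Big).
$$

The function differentiated by $Y_t$ involves only the forward flow, so (5.3) applies to it. By Lemma 5.3 (1), $f=O_1(1)$, and hence $(S_x^{\tau'}f_e)=O_0(1)$ uniformly in $\tau'$. The Schur test and Lemma 5.3 (3) give
$$
\frac{|\mathcal Z'(t)|}{\mathcal Z(t)}\le C\|v(t)\|\Big(\int_t^Te^{-(t'-t)/2}\|v(t')\|\,dt'+e^{-(T-t)/2}\mathcal D(\beta)^{1/2}\Big).
$$
Integrating in $t$, we get $\log\mathcal Z(0)\le C\int_0^T\|v\|^2dt+C\mathcal D(\beta)$.

Now apply (5.4) with $\mu=\nu$, $\mu'=\nu_{-T}$ and $G=G_0$. By (3.3),
$$
\int_0^T\sum_ev_e(t)\,\nu_t(f_e)\,dt\le\Sigma(T)+C\int_0^T\|v\|^2dt+C\mathcal D(\beta).
$$
The choice $v_e(t)=\nu_t(f_e)/2C$ completes the proof. $\square$

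### 5.5 Holonomies

This is the only place where Assumption (M) is used.

**Proposition 5.5** *Let $\tau\ge\log(1/\epsilon)$. For every array $g=(g_{ei})$ there are arrays $g',g''$ such that*
$$
\operatorname{div}\sum_ig_{ei}F_i=\operatorname{div}\sum_x\big(g'_{ex}S_x^\tau+g''_{ex}U_x^\tau\big),\qquad|g'|_2+|g''|_0\le C|g|_2 .
$$
*The constant depends on $\epsilon$ and $\delta$, but not on $\tau$ or the graph.*

**Proof.** To each $i\in\mathcal V\cup\mathcal E$ associate a pair of sites: $x=y=i$ if $i$ is a site, and $(x,y)=i$ if $i$ is an edge. We move $S_x^\tau$ along $U_y^\tau$.

**(a) The transported fields.** Let $J$ be one of the intervals $[-0.4\ell,0.4\ell]$ and $[0.1\ell,0.9\ell]$. Their interiors cover $\mathbb R/\ell\mathbb Z$. Choose a subordinate partition of unity $\chi_J$. Choose also $\tilde\chi_J$, supported in the interior of $J$ and equal to $1$ near $\operatorname{supp}\chi_J$.

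On the region $\{\phi_y\in J\}$, set
$$
Y_i=e^{4\phi_y}\Big(\bar U_y+\epsilon\tilde\chi_J(\phi_y)\sum_j\upsilon_{yj}F_j\Big).
$$
Its flow $\Psi_b$ preserves this region. We consider only $|b|\le\max_{b'\in\mathcal B}|b'|$. Since $Y_i\phi_y=O(\epsilon)$, orbits starting in $\operatorname{supp}\chi_J$ stay in the set where $\tilde\chi_J=1$. There $Y_i=e^{4\phi_y}U_y^\tau$.

The field $Y_i^\circ=\partial_{u_y}$ commutes with every $D_\alpha$. By Lemma 5.3 (1), Lemma 5.1 therefore applies to $\pm Y_i$ with $\lambda=0$ and $k\le3$. Also $\operatorname{div}Y_i=O_2(\epsilon)$.

The factor $e^{4\phi_y}$ ensures that $[e^{4\phi_y}\bar U_y,F_y]=0$. Hence Lemmas 5.2 and 5.3 give
$$
[Y_i,\bar S_x]=\epsilon\varrho_i\bar S_x+\epsilon\sum_j\varrho'_{ij}F_j,\qquad[Y_i,F_l]=\epsilon\sum_j\varrho''_{ilj}F_j .
$$
These coefficients contain at most one $D$-derivative of $\upsilon$. So they are $O_2(1)$, and they differ from their values at $\epsilon=0$ by $O_0(\epsilon)$.

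Since $\partial_b\Psi_b^*Z=[Y_i,\Psi_b^*Z]$, we obtain $\Psi_b^*S_x^\tau=\zeta_i\bar S_x+\epsilon\sum_j\gamma_{ij}F_j$, where
$$
\partial_b\zeta_i=Y_i\zeta_i+\epsilon\varrho_i\zeta_i,\qquad\partial_b\gamma_{ij}=Y_i\gamma_{ij}+\zeta_i\varrho'_{ij}+\epsilon\sum_l\gamma_{il}\varrho''_{ilj},
$$
with $\zeta_i=1$ and $\gamma_{ij}=\sigma_{xj}$ at $b=0$. Thus
$$
G_i^{J,b}:=\epsilon^{-1}\big(\Psi_b^*S_x^\tau-\zeta_iS_x^\tau\big)=\sum_jm_{ij}F_j,\qquad m_{ij}=\gamma_{ij}-\zeta_i\sigma_{xj}.\tag{5.5}
$$
Applying Lemma 5.1 to $\zeta,\gamma$ and then to $\zeta-1$, $\gamma-\gamma^\circ$, we get
$$
\zeta,\,m=O_2(1),\qquad m-m^\circ=O_0(\epsilon).\tag{5.6}
$$

**(b) The leading term.** Let $e$ be an edge not containing $x$. By Lemma 5.3 (2), $\sigma^\circ_{xe}=0$ and $(\varrho'_{ie})^\circ=-e^{4\phi_y}\tilde\chi_JS_x\upsilon^\circ_{ye}=0$. Hence $m^\circ_{ie}=0$. The central fields of the sites and of the edges containing $x$ are linearly independent where the actions are positive. We can therefore read off $m^\circ$ from the field $(G_i^{J,b})^\circ$.

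We compute this field on $\operatorname{supp}\chi_J$, for a fixed graph and fixed $\tau$. Lift $\phi_x$ to $[-\ell,\ell]$, using the lift in $J$ if $x=y$. Let
$$
\mathsf X_f=\sum_v\big((\partial_vf)X_v-(X_vf)\partial_v\big),
$$
so that $A=A^\circ+\epsilon\mathsf X_W$ and $[A,\partial_{s_x}]=-\epsilon\mathsf X_{\partial_{s_x}W}$. The same relation holds for $\partial_{u_y}$. Write $W_t=W\circ\Phi^\circ_t$. Up to $O(\epsilon^2)$, the definitions give
$$
e^{-\phi_x}S_x^\tau=\partial_{s_x}-\epsilon\int_0^\tau\mathsf X_{\partial_{s_x}W_t}\,dt-\epsilon(\partial_{s_x}W_\tau)\partial_x,
$$
$$
e^{4\phi_y}U_y^\tau=\partial_{u_y}+\epsilon\int_{-\tau}^0\mathsf X_{\partial_{u_y}W_t}\,dt-\epsilon(\partial_{u_y}W_{-\tau})\partial_y .
$$
To the same order, the bracket of the second field with the first is
$$
-\epsilon\Big(\int_{-\tau}^\tau\mathsf X_{\partial_{u_y}\partial_{s_x}W_t}\,dt+(\partial_{u_y}\partial_{s_x}W_\tau)\partial_x-(\partial_{u_y}\partial_{s_x}W_{-\tau})\partial_y\Big).
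$$

Integrate this along $\partial_{u_y}$ from $0$ to $b$. The second term becomes a difference of two values of $\partial_{s_x}W_\tau=O(e^{-\tau})$. The third term is $O(e^{-3\tau})$. We obtain
$$
(G_i^{J,b})^\circ=-e^{\phi_x}\mathsf X_M+O(e^{-\tau}),\qquad M=\int_{\mathbb R}\big[(\partial_{s_x}W_t)\circ\Psi^\circ_b-\partial_{s_x}W_t\big]dt.
$$
Only the boundedly many terms of $W$ that contain both $x$ and $y$ contribute. The error bound also holds for derivatives in the actions, so it survives division by the weights of the edge fields. Since $e^{-\tau}\le\epsilon$, the error contributes $O_0(\epsilon)$ to $m^\circ$.

By (5.6), $m$ is therefore given on $\operatorname{supp}\chi_J$, up to $O_0(\epsilon)$, as follows.

- If $i=x$ is a site, then $M$ is the sum of $M_b^P(z_x)$, which does not depend on $\phi_x$, and of edge terms proportional to $\delta$. Up to $O_0(\delta)$, the only non-zero entry of the row is $m_{ii}=-e^{\phi_x}\partial_IM_b^P$.
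- If $i=(x,y)$ is an edge, then $M=\delta M_b^V(z_x,z_y)$ and $(X_x+X_y)M=0$. Hence $m_{ii}=\delta e^{\phi_x}\partial_\phi M_b^V/(a_xa_y)$. The entries $m_{ix}$ and $m_{iy}$ are $O(\delta)$, and all others vanish.

**(c) Inversion.** Let $\delta_i=1$ for sites and $\delta_i=\delta$ for edges. Restoring the labels $J,b$ on $m$, define the global fields
$$
G_i=\delta_i^{-2}\sum_J\sum_{b\in\mathcal B}\chi_J(\phi_y)\,m_{ii}^{J,b}\,G_i^{J,b}=\sum_jn_{ij}F_j,
\qquad n_{ij}=\delta_i^{-2}\sum_{J,b}\chi_J(\phi_y)\,m_{ii}^{J,b}m_{ij}^{J,b}.
$$
By (b), in blocks corresponding to sites and edges,
$$
n=\begin{pmatrix}n_1&0\\n_3&n_2\end{pmatrix}+O_0(\delta+\epsilon/\delta).
$$
Here $n_3=O_0(1)$. The blocks $n_1$ and $n_2$ are diagonal, and by (M) their entries are at least $c_0e^{-2\ell}$. So the triangular matrix has an inverse which is $O_0(1)$. For $\eta$ small, a Neumann series gives $n^{-1}=O_0(1)$.

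From now on constants may depend on $\epsilon$ and $\delta$. We have $n=O_2(1)$, and the identity $Dn^{-1}=-n^{-1}(Dn)n^{-1}$ gives $n^{-1}=O_2(1)$. Insert $F=n^{-1}G$ and use (5.5). Then $\sum_ig_{ei}F_i$ is a sum, over $J$ and $b\in\mathcal B$, of fields
$$
\sum_i\hat g_{ei}\big(\Psi_b^*S_x^\tau-\zeta_iS_x^\tau\big),\tag{5.7}
$$
where $|\hat g|_2\le C|g|_2$ and $\hat g_{ei}$ is supported in $\{\phi_y\in\operatorname{supp}\chi_J\}$.

**(d) Removing the holonomy.** The terms of (5.7) containing $\zeta_i$ already have the required form. For the others, let $\mathcal P_bf=(f\circ\Psi_b)\operatorname{Jac}\Psi_b$ be the pull-back of densities. It satisfies
$$
\partial_b\mathcal P_bf=\operatorname{div}\big((\mathcal P_bf)Y_i\big),\qquad\operatorname{div}\big((\mathcal P_bf)\,\Psi_b^*Z\big)=\mathcal P_b\operatorname{div}(fZ).
$$
By the first identity and Lemma 5.1, $\mathcal P_{\pm b}$ is bounded in the norms $|\cdot|_k$ for $k\le2$.

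Set $\check g_{ei}=\mathcal P_{-b}\hat g_{ei}$ and $f_{ei}=\operatorname{div}(\check g_{ei}S_x^\tau)$. Then $|\check g|_2+|f|_0\le C|g|_2$, and
$$
\operatorname{div}\big(\hat g_{ei}\Psi_b^*S_x^\tau\big)=\mathcal P_bf_{ei}=\operatorname{div}\big(\check g_{ei}S_x^\tau\big)+\operatorname{div}\Big(\Big(\int_0^b\mathcal P_{b'}f_{ei}\,db'\Big)Y_i\Big).
$$
All these functions are supported where $Y_i=e^{4\phi_y}U_y^\tau$, and they extend smoothly by zero. Summing over $i$, $J$ and $b$ proves the proposition. $\square$

### 5.6 Proof of Theorem 3.1

Take $\tau=T+\log(1/\epsilon)$. By Propositions 5.4 and 5.5, it suffices to write $j_{xy}$ and $\psi_y-\psi_x$ in the form $\operatorname{div}\sum_ig_{ei}F_i$, where $e=(x,y)$ and $g$ is local.

The field $A_x=H_xF_x$ is divergence free, so (3.1) gives
$$
j_{xy}=\tfrac12\epsilon\delta\operatorname{div}\big(V(z_x,z_y)(H_xF_x-H_yF_y)\big).
$$

For the thermometers, set
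$$
\Gamma_e=e^{-H}\int_0^{I_x}\!\!\int_0^{I_y}e^H\,dI_y'\,dI_x'=\int_0^{I_x}\!\!\int_0^{I_y}e^{-r-r'+\epsilon\left(W(I_x-r,\,I_y-r')-W(I_x,I_y)\right)}\,dr'\,dr.
$$
The second expression shows that $\Gamma$ is local and divisible by $a_xa_y$. The first gives $\partial_x\Gamma_e=-H_x\Gamma_e+\psi_y/H_y$, and the same identity with $x$ and $y$ exchanged. Since $H_y\partial_x-H_x\partial_y$ is divergence free,
$$
\psi_y-\psi_x=(H_y\partial_x-H_x\partial_y)\Gamma_e=\operatorname{div}\Big(\frac{H_xH_y\Gamma_e}{a_xa_y}F_e\Big).\qquad\square
$$

### 5.7 Proof of Theorem 3.2

We use the following special case of [Wu, Theorem 2.1]. Let $\mu$ be a probability measure on a finite product of copies of a Polish space. Let $c_{xy}$ be the largest total variation distance between two conditional laws of coordinate $x$, given configurations that differ only at $y$. If $\max_x\sum_yc_{xy}\le\frac12$, then
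$$
\mathrm{Var}_\mu(G)\le2\sum_x\mu(\mathrm{Var}_xG),\qquad G\in L^2(\mu),
$$
where $\mathrm{Var}_x$ is the conditional variance in coordinate $x$.

**Static estimates.** Consider the measures with density proportional to $\exp\sum_x(-\beta'_xh_x+v'_x\psi_x)$, where $\beta'_x\in[\beta_-/2,2\beta_+]$ and $|v'_x|\le c_1$. The conditional law of $z_x$ depends only on sites within distance $2$. It has density $e^{O(\epsilon+c_1)}$ with respect to the normalized measure $e^{-\beta'_xI}dI\,d\phi\,dq$. So the above inequality applies when $\epsilon$ and $c_1$ are small. It bounds the variances of $\sum_xv_xh_x$ and $\sum_xv_x\psi_x$ by $C\|v\|^2$.

Taylor's formula for the logarithmic moment generating function under $\nu$, together with (5.4) and (3.3), now gives
$$
\sum_xv_x(\nu_t-\nu)(h_x)\le\Sigma(t)+C\|v\|^2\qquad\text{if }\beta-v\in[\beta_-/2,2\beta_+]^{\mathcal V},\tag{5.8}
$$
$$
\sum_xv_x(\nu_t-\nu)(\psi_x)\le\Sigma(t)+C\|v\|^2\qquad\text{if }\max_x|v_x|\le c_1.\tag{5.9}
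$$

**(1)** Let $\theta\in\,]0,1]$ and $0\le t\le T$. Let $f$ be the minimizer in the definition of $K_{\theta T}$. By truncation, $f$ takes values in $[\beta_-,\beta_+]$. By (3.1) and Theorem 3.1,
$$
\sum_xf_x(\nu_t-\nu)(h_x)=\int_0^t\sum_{(x,y)\in\mathcal E}(f_y-f_x)\,\nu_{t'}(j_{xy})\,dt'\le C\big(T\mathcal D(f)\Lambda(T)\big)^{1/2}.
$$
Let $\kappa=1+\beta_-/(2\beta_+)$. The vector $v=\kappa(\beta-f)$ is admissible in (5.8), so
$$
\sum_x(\beta_x-f_x)(\nu_t-\nu)(h_x)\le\kappa^{-1}\Sigma(t)+C\|\beta-f\|^2.
$$
The two left-hand sides add up to $\Sigma(t)$. Since $\kappa>1$, we obtain
$$
\Sigma(t)\le CK_{\theta T}+C\big(K_{\theta T}\Lambda(T)/\theta\big)^{1/2},\qquad0\le t\le T.\tag{5.10}
$$
For $T\ge1$ we have $\mathcal D(\beta)\le CK_T$, because $\|L\|\le2d$. Taking $\theta=1$ and $t=T$ in (5.10) gives $\Lambda(T)\le CK_T$. This proves (1).

**(2)** The functions $\psi_x$ are bounded. We may therefore take for $v$ in (5.9) a small multiple of $\nu_t(\psi)-\nu(\psi)$, which gives
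$$
\|\nu_t(\psi)-\nu(\psi)\|^2\le C\Sigma(t).
$$
As a function of $z_x$, the difference $B-\beta_xH$ oscillates by at most $C\sum_{y\sim x}|\beta_y-\beta_x|$. Hence (3.2) gives $\|\nu(\psi)-(1+\beta)^{-1}\|^2\le C\mathcal D(\beta)$.

Let $w$ and $\bar\Sigma(T)$ be the averages of $\nu_t(\psi)$ and $\Sigma(t)$ over $[0,T]$. By convexity and Theorem 3.1,
$$
\|w-(1+\beta)^{-1}\|^2+T\mathcal D(w)\le C\big(\bar\Sigma(T)+\Lambda(T)\big).\tag{5.11}
$$
Choose a Lipschitz function $\varphi$ on $\mathbb R$ with $\varphi((1+b)^{-1})=b$ for $b\in[\beta_-,\beta_+]$. Using $f_x=\varphi(w_x)$ in the definition of $K_T$, we get
$$
K_T\le C\big(\bar\Sigma(T)+\Sigma(T)+\mathcal D(\beta)\big)\qquad\text{for all }T>0.\tag{5.12}
$$
Write (5.12) at time $T'$ and average over $T'\in[T/2,T]$. Since $\Sigma\ge0$, $K_{T'}\ge K_T/2$ and $\bar\Sigma(T')\le2\bar\Sigma(T)$, this proves (2).

**(3)** By (5.10), $\bar\Sigma(T)\le CK_{\theta T}+C\Lambda(T)/\theta$. Inserting this into (5.12) gives $K_T\le CK_{\theta T}+C\Lambda(T)/\theta$, which is (3). $\square$
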